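\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\SR}{\textnormal{\textsc{SharedRestrictions}}}
\DeclareMathOperator*{\E}{\mathbb{E}}

\title{A Polynomial Pass-Approximation Lower Bound\\ for Semi-Streaming Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every semi-streaming algorithm that outputs a
$(1-\eps)$-approximate maximum bipartite matching makes
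$\Omega(1/\sqrt{\eps})$ passes, for every constant $\eps>0$. The best previous
bound was $\Omega(\log(1/\eps))$, by Liu, Naidu, Nguyen, and Sundaresan (2026).
Since $O(1/\eps^2)$ passes suffice, the pass complexity of the problem is
$(1/\eps)^{\Theta(1)}$.

The bound is unconditional. It also holds under vertex arrivals, for bipartite
vertex cover, and for the number of rounds of two-party protocols with
near-linear communication. For two-party matching we give an upper bound of
$O(1/\eps)$ rounds as well. Earlier hierarchies of Ruzsa--Szemer\'edi graphs lose
a constant factor in $\eps$ with each pass. Ours uses lopsided graphs and shares
each inner instance among all outer matchings, so that the costs of the levels
add rather than multiply.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the number of passes needed to find a nearly maximum
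matching in an insertion-only stream. The edges of an $n$-vertex bipartite graph
$G$ arrive one at a time. A \emph{semi-streaming} algorithm \cite{FKMSZ05} reads
them several times using $n\cdot\mathrm{polylog}(n)$ bits of memory, and must then
list the edges of a matching whose size is at least $1-\eps$ times the optimum.
For fixed $\eps$, a constant number of passes is enough. We ask how this constant
grows: can it be polylogarithmic in $1/\eps$, or must it be polynomial?

\paragraph{Upper bounds.}
The best known bound that does not depend on $n$ is $O(1/\eps^2)$ passes. It was
obtained for vertex arrivals in \cite{Kap13}, for edge arrivals in \cite{ALT21},
and recently for general graphs in \cite{Ter26}. The analysis of the algorithm of
\cite{ALT21} is tight \cite{KNWW26}. If the number of passes may grow with $n$,
then $O((\log n)/\eps)$ passes suffice \cite{AG18,A25}.

\paragraph{Lower bounds.}
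For one pass, a line of work that began with \cite{GKK12,Kap13} has shown that
the ratio $1/2$ of the greedy algorithm is optimal \cite{AJX26a,AJX26b}. For many
passes, \cite{AS23} proved an $\Omega(\log(1/\eps))$ bound under an unproven
hypothesis on the density of Ruzsa--Szemer\'edi (RS) graphs. With no hypothesis,
\cite{KN24} ruled out ratios above $8/9$ in two passes. Liu, Naidu, Nguyen, and
Sundaresan \cite{LNNS26} then ruled out ratios above $1-3^{-p}$ in $p$ passes,
which makes the $\Omega(\log(1/\eps))$ bound unconditional. This left an
exponential gap to the upper bounds. We replace $3^{-p}$ by an inverse quadratic.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for all
sufficiently large $n$ and every integer $p$ with
$2\le p\le \frac{\log\log n}{6\log\log\log n}$. Let
\[
   \eps_p:=\frac1{3(p+1)^2},\qquad \eta:=(Cp^2\log\log n)^{-p}.
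\]
Suppose a randomized $p$-pass streaming algorithm outputs a
$(1-\eps_p)$-approximate maximum matching of every $n$-vertex bipartite graph with
probability at least $n^{-\eta}$. Then it uses at least
$n^{1+\eta}\ge n\cdot2^{\sqrt{\log n}}$ bits of space, even under vertex arrivals.
The same holds for outputting a $(1+\eps_p/2)$-approximate minimum vertex cover.
\end{theorem}

Thus, for every constant $\eps\le1/27$, a semi-streaming
$(1-\eps)$-approximation needs at least $\lfloor1/\sqrt{3\eps}\rfloor$ passes. If
$\eps$ depends on $n$, the bound is
$\Omega(\min\{1/\sqrt\eps,\ \log\log n/\log\log\log n\})$. The ratio in
Theorem~\ref{thm:main} improves on $1-3^{-p}$ for every $p\ge4$; for $p\le3$ the
earlier ratios are stronger under edge arrivals. We also drop the assumption of
\cite{LNNS26} that the algorithm outputs a valid matching on the runs where it
fails.

We do not reach $\Omega(1/\eps^2)$, which would match the known algorithms. Our
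instances are already hard for two players, and for two players that bound is
false.

\begin{theorem}\label{thm:two}
Let the edges of an $n$-vertex bipartite graph be partitioned among players.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $n,p,\eps_p,\eta$ be as in Theorem~\ref{thm:main}. A two-party protocol
with $p$ messages that solves either problem of Theorem~\ref{thm:main} with
probability at least $n^{-\eta}$ communicates at least $n^{1+\eta}$ bits.
\item For $2\le k\le n$ and $1/n\le\eps<1$, there is a deterministic $k$-party
blackboard protocol that finds a $(1-\eps)$-approximate maximum matching in
$O(\sqrt k/\eps)$ rounds. Each player writes $O(n\log n)$ bits per round.
\end{enumerate}
\end{theorem}

For constant $\eps$, the exponent of $1/\eps$ therefore lies in $[1/2,1]$ for two
parties and in $[1/2,2]$ for streaming. A proof of $\Omega(1/\eps^2)$ passes through
blackboard communication would need $\Omega(1/\eps^2)$ players. The exact exponents
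remain open. Like \cite{KN24,LNNS26}, and unlike \cite{AS23}, we prove nothing about
algorithms that only estimate the size of a maximum matching.

\paragraph{Related work.}
Exact matching and directed reachability need $\Omega(\log n/\log\log n)$
semi-streaming passes \cite{GO13}, and nearly quadratic space when the number of
passes is $o(\sqrt{\log n})$ \cite{CKP21}. These bounds do not apply to constant
$\eps$. We use the standard reduction from vertex-disjoint paths to bipartite
matching, as does \cite{AS23}. Hierarchies of RS-type graphs were developed for
maximal independent sets in \cite{AKNS24}.

\paragraph{Road map.}
Section~\ref{sec:prelims} fixes notation and defines our gadget, which is
constructed in Appendix~\ref{app:gadget}. Section~\ref{sec:overview} explains the
ideas informally. Section~\ref{sec:comm} proves a communication lower bound, and
Section~\ref{sec:reduction} derives Theorem~\ref{thm:main} and
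Theorem~\ref{thm:two}(i) from it. Section~\ref{sec:upper} proves
Theorem~\ref{thm:two}(ii).

\section{Preliminaries}\label{sec:prelims}

\paragraph{Notation.}
We use $\log$ for $\log_2$ and $[m]$ for $\{1,\dots,m\}$. The prefixes of a tuple
$y$ are denoted $y_{<j}$ and $y_{\le j}$. The matching number of $G$ is $\mu(G)$.
Entropy and mutual information are denoted $\HH$ and $\II$. The \emph{deficiency}
of a random variable $X$ with values in a given finite set $\mathcal X$ is
$\Delta(X):=\log|\mathcal X|-\HH(X)$. If $X$ is uniform on $\mathcal X$, then for
every random variable $W$,
\begin{equation}\label{eq:def-mi}
   \II(X;W)=\E_{w\sim W}\Delta(X\mid W=w).
\end{equation}

\paragraph{Models.}
Under \emph{vertex arrivals}, the stream lists the left vertices one at a time,
each with all of its edges. Every pass sees the same order. In a communication
protocol, each player sees its own input and a shared blackboard. The \emph{cost}
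is the worst-case total number of bits written. A deterministic protocol of cost
$b$ has at most $2^b$ transcripts. In a two-party protocol with $p$ messages, Alice
and Bob alternate, starting with Alice, and the receiver of the last message
produces the output.

\paragraph{Lopsided RS Graphs.}
We need many large induced matchings in a bipartite graph in which one side is
about $q$ times as large as the other. It is convenient to write the matchings as
injections.

\begin{definition}[$(q,t)$-system]\label{def:system}
A \emph{$(q,t)$-system} consists of nonempty finite sets $B$ and $U$, injections
$\phi_1,\dots,\phi_t\colon B\to U$, and sets $K_1,\dots,K_t\subseteq B$ such that:
\begin{enumerate}[label=(L\arabic*),leftmargin=3em]
\item\label{L1} $|U|\le1.01\,q\,|B|$;
\item\label{L2} $|K_i|\le1.01\,|B|/q$ for every $i$;
\item\label{L3} if $i'\ne i$ and $\phi_{i'}(y)\in\phi_i(B)$, then $y\in K_i$.
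\end{enumerate}
\end{definition}

Consider the union of the $t$ matchings $\{(\phi_i(y),y):y\in B\}$. Property
\ref{L3} says that only the $i$-th matching has edges between $\phi_i(B)$ and
$B\setminus K_i$. A disjoint union of copies of a $(q,t)$-system is again a
$(q,t)$-system.

\begin{proposition}[cf.\ \cite{FLNRRS02,GKK12,Kap13}]\label{prop:system}
There is an absolute constant $C_0$ such that for all integers $q,t\ge2$ there is a
$(q,t)$-system with $\log|B|\le C_0\,q^2\log t\cdot\log(q\log t)$.
\end{proposition}

Lopsided RS graphs of this kind were used for one-pass lower bounds in
\cite{GKK12,Kap13}, building on \cite{FLNRRS02}. We need the dependence on $q$
explicitly, so Appendix~\ref{app:gadget} contains a short proof.

\section{Technical Overview}\label{sec:overview}

\subsection{Prior Work}

\paragraph{The one-pass lower bound of \cite{GKK12}.}
The stream first shows a random subgraph of a union of $t$ induced matchings. It
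then shows auxiliary edges that make one of these matchings essential. An
algorithm that stores much less than $t$ bits per vertex has by then forgotten
almost all of that matching. The essential edges make up about a third of the
optimum.

\paragraph{The hierarchies of \cite{KN24,LNNS26}.}
To handle one more pass, every edge of an RS graph is replaced by an independent
hard instance. The first pass only reveals which instances matter. Those
instances account for a third of the new optimum, so after $p$ levels the
essential edges are a $3^{-p}$ fraction. A constant-factor loss is built into this
step: whole inner instances are placed on an induced matching, and when there are
many induced matchings, a typical one covers at most about half of the vertices.

\subsection{Our Approach}

\paragraph{Hiding only the entrances.}
We work with vertex-disjoint paths in a layered digraph. An inner instance is a
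digraph with a layer of \emph{entrances}, a layer of sinks, and many possible
\emph{patterns}. A pattern is a set of about a $1/q$ fraction of the entrances that
can be linked to all the sinks by disjoint paths. The digraph does not depend on
which pattern is used. So there is no need to hide it: an algorithm that does not
know the pattern cannot tell which of its arcs are worth storing.

To add a level, take a $(q,t)$-system and place \emph{one} inner instance on each
$y\in B$. All $t$ matchings share this instance. Place a group of new entrances on
each $u\in U$. For every $i$ and $y$, match the group $\phi_i(y)$ to an independent
random pattern of instance $y$. The $i$-th pattern of the new instance consists of
the groups in $\phi_i(B)$. An algorithm that does not know $i$ learns almost nothing
in one pass about the inner patterns that $i$ selects.

\paragraph{The cost of a level.}
Arcs of the other matchings also leave the $i$-th pattern, and the algorithm may
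use them. By \ref{L3}, they only enter the instances in $K_i$, which are about a
$1/q$ fraction of all instances. With $q=p+1$, a constant fraction of the $N$ sinks
escapes this at all $p$ levels. Each such sink is the end of \emph{exactly one} path
from the sources. Meanwhile, each level adds a single layer of about $qN$
vertices. The graph has $O(p^2N)$ vertices and $\Omega(N)$ essential paths, which
gives $\eps=\Omega(1/p^2)$.

\paragraph{The communication game.}
Finding the essential paths amounts to chasing pointers through $p+1$ tables. Our
game is a variant of the \textsc{HiddenRestrictions} game of \cite{LNNS26}. There, a
table is indexed by all earlier pointers. Here, because inner instances are
shared, it is indexed only by the latest one. The induction in
\cite[Section~6]{LNNS26} adapts to this change, and Section~\ref{sec:comm} follows
it, with full proofs. The main new ingredient is the graph of
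Section~\ref{sec:reduction}.

\section{The Communication Lower Bound}\label{sec:comm}

The game \SR{} is specified by nonempty finite sets $B_1,\dots,B_p$ and integers
$t_1,\dots,t_p\ge2$. Put $t_0:=1$ and $t_{p+1}:=2$. Let
\[
   \Omega_j:=B_1\times\dots\times B_j,\qquad N:=|\Omega_p|,
\]
where $\Omega_0$ contains only the empty tuple. The input consists of independent,
uniformly random tables
\[
   F_j\colon\Omega_j\times[t_j]\to[t_{j+1}],\qquad j=0,\dots,p.
\]
The \emph{pointers} of $y\in\Omega_p$ are
\[
   I_0(y):=1,\qquad I_{j+1}(y):=F_j\bigl(y_{\le j},I_j(y)\bigr).
\]
The pointer $I_{j+1}(y)$ depends only on $y_{\le j}$ and $F_0,\dots,F_j$. We may
therefore regard $I_{j+1}$ as a random element of $[t_{j+1}]^{\Omega_j}$. It is
uniform, because for fixed $F_0,\dots,F_{j-1}$ it consists of distinct entries of
$F_j$. The players \emph{win} if they output a set $Y\subseteq\Omega_p$ with
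$|Y|\ge N/100$, together with the correct value of $I_{p+1}(y)$ for every $y\in Y$.

\begin{definition}[Staggered protocol]\label{def:staggered}
Each table is given to one player, and consecutive tables are given to different
players. A protocol is \emph{staggered} if it runs in stages $0,\dots,p-1$, the
holder of $F_j$ is silent in stage $j$, and the output is determined by the
transcript, the tables $F_0,\dots,F_{p-1}$, and the random coins.
\end{definition}

\begin{theorem}\label{thm:game}
Suppose that
\begin{equation}\label{eq:growth}
   t_{j-1}\ge t_j\,|B_j|\log t_{j+1}\qquad\text{for }2\le j\le p.
\end{equation}
If a staggered protocol of cost $b$ wins \SR{} with probability $\rho$, then
\[
   b\ \ge\ \frac{t_p}{2p}\Bigl(\frac{\rho N}{100}-1\Bigr).
\]
\end{theorem}

\subsection{An Information Bound for Selected Entries}

The next lemma is the restriction bound of \cite[Section~6.1]{LNNS26}. We give a
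shorter proof using an exponential moment.

\begin{lemma}\label{lem:select}
Let $A$ and $S$ be finite sets with $\ell:=\log|S|>0$. Let $X$ be a random element
of $S^{A\times[t]}$ and let $J$ be a random element of $[t]^A$. For fixed
$g\in[t]^A$, write $X_g:=(X_{a,g(a)})_{a\in A}\in S^A$. Then
\[
   \E_{g\sim J}\Delta(X_g)\ \le\ \frac2t\,\Delta(X)+\ell\,\Delta(J).
\]
\end{lemma}

\begin{proof}
Order $A\times[t]$ arbitrarily and set
$w_{a,i}:=1-\HH(X_{a,i}\mid X_{<(a,i)})/\ell\in[0,1]$. By the chain rule,
$\sum_{a,i}w_{a,i}=\Delta(X)/\ell$. Let $w(g):=\sum_aw_{a,g(a)}$. Expanding $\HH(X_g)$ in
the same order conditions each entry on fewer variables, so
$\Delta(X_g)\le\ell\,w(g)$. By Jensen's inequality and $2^x\le1+x$ for $x\in[0,1]$,
\[
   \E[w(J)]+\HH(J)
   =\E_{g\sim J}\log\frac{2^{w(g)}}{\Pr[J=g]}
   \le\log\sum_{g}2^{w(g)}
   \le\sum_{a}\log\Bigl(t+\sum_iw_{a,i}\Bigr).
\]
Since $\log(1+x)\le2x$ for $x\ge0$, the right side is at most
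$|A|\log t+2\Delta(X)/(t\ell)$. Hence $\E[w(J)]\le\Delta(J)+2\Delta(X)/(t\ell)$.
Multiplying by $\ell$ proves the lemma.
\end{proof}

\subsection{Inductive Proof of Theorem~\ref{thm:game}}

By fixing the coins, we may assume that the protocol is deterministic and wins
with probability at least $\rho$. For $0\le j\le p$, let $\Pi_j$ be the transcript
of stages $0,\dots,j-1$, and define
\[
   W_j:=(\Pi_j,F_0,\dots,F_{j-1}),\qquad \Psi_j:=\II(I_{j+1};W_j).
\]
Here $W_0$ is empty, so $\Psi_0=0$.

\begin{lemma}\label{lem:invariant}
For every $j\in[p]$, we have
$\Psi_j\le 2b/t_j+|B_j|\log t_{j+1}\cdot\Psi_{j-1}$.
\end{lemma}

We deduce the theorem before proving the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Lemma~\ref{lem:invariant} gives $t_1\Psi_1\le2b$. Together with \eqref{eq:growth}, it
gives $t_j\Psi_j\le2b+t_{j-1}\Psi_{j-1}$ for $j\ge2$. Hence $\Psi_p\le2pb/t_p$.

The output is a function of $W_p$. Let $E$ be the indicator of winning. Given $W_p$
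and $E=1$, at least $N/100$ of the $N$ binary entries of $I_{p+1}$ are determined.
Therefore
\[
   \HH(I_{p+1}\mid W_p)\le1+\HH(I_{p+1}\mid W_p,E)\le1+N-\rho N/100 .
\]
As $\HH(I_{p+1})=N$, we get $\Psi_p\ge\rho N/100-1$. The two bounds on $\Psi_p$ prove
the theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:invariant}]
Let $T:=(\Pi_j,F_0,\dots,F_{j-2})$. Thus $T$ is $W_{j-1}$ together with the messages
of stage $j-1$, and $W_j=(T,F_{j-1})$.

The inputs that produce a given transcript prefix form a product set, with one
factor for each player. This remains true when some tables are also fixed. So the
players' inputs are independent conditioned on any value of $W_{j-1}$, and likewise
conditioned on any value of $T$. We make three observations.
\begin{enumerate}[label=(\alph*)]
\item $\II(F_j;T)\le b$. Indeed, $F_j$ is independent of $F_0,\dots,F_{j-2}$, so
$\II(F_j;T)=\II(F_j;\Pi_j\mid F_0,\dots,F_{j-2})\le\HH(\Pi_j)\le b$.

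\item $\II(I_j;T)=\Psi_{j-1}$. Indeed, once $W_{j-1}$ is fixed, $I_j$ is a function of
$F_{j-1}$. The holder of $F_{j-1}$ is silent in stage $j-1$, so the messages of that
stage are a function of the other players' inputs. They are therefore independent
of $I_j$ given $W_{j-1}$.

\item $F_j$ and $F_{j-1}$ are independent given $T$, since different players hold
them.
\end{enumerate}

View $F_j$ as an array $X$ indexed by $\Omega_{j-1}\times[t_j]$, with entries
\[
   X_{a,i}:=\bigl(F_j((a,y_j),i)\bigr)_{y_j\in B_j}\in[t_{j+1}]^{B_j}.
\]
Then $I_{j+1}=X_g$ for $g=I_j$. A value of $W_j$ determines a value $\tau$ of $T$ and a
value $g$ of $I_j$. By (c), the law of $I_{j+1}$ given this value of $W_j$ is the law
of $X_g$ given $T=\tau$. Apply \eqref{eq:def-mi}, and then Lemma~\ref{lem:select} for
each $\tau$ with $\ell=|B_j|\log t_{j+1}$:
\begin{align*}
   \Psi_j
   &=\E_{\tau}\ \E_{g\sim(I_j\mid T=\tau)}\Delta(X_g\mid T=\tau)\\
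   &\le\E_\tau\Bigl[\frac2{t_j}\Delta(F_j\mid T=\tau)+\ell\,\Delta(I_j\mid T=\tau)\Bigr]
   =\frac2{t_j}\,\II(F_j;T)+\ell\,\II(I_j;T).
\end{align*}
The lemma now follows from (a) and (b).
\end{proof}

\section{From Communication to Streaming}\label{sec:reduction}

Let $p\ge2$ and $q:=p+1$. For each $j\in[p]$, fix a $(q,t_j)$-system with sets $B_j$
and $U_j$, injections $\phi^j_i$, and subsets $K^j_i$. The values $t_j$ are chosen in
Section~\ref{sec:params}. We turn an input $F_0,\dots,F_p$ of \SR{} into a digraph
$D$, and then into a bipartite graph $G$.

\subsection{The Layered Graph}

\paragraph{Layers.}
The digraph $D$ has disjoint layers $V_0,\dots,V_{p+2}$. For $0\le j\le p+1$,
$y\in\Omega_p$, and $i\in[t_j]$, we name a vertex $[y,i]_j\in V_j$.
\begin{itemize}
\item $V_0:=\Omega_p\times[1]$ and $V_{p+1}:=\Omega_p\times[2]$. In these layers,
$[y,i]_j:=(y,i)$. The vertices of $V_0$ are the \emph{sources}.
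\item For $j\in[p]$, let
$V_j:=B_1\times\dots\times B_{j-1}\times U_j\times B_{j+1}\times\dots\times B_p$ and
\[
   [y,i]_j:=\bigl(y_1,\dots,y_{j-1},\ \phi^j_i(y_j),\ y_{j+1},\dots,y_p\bigr).
\]
A vertex in these layers may have several names, or none.
\item $V_{p+2}:=\Omega_p$. Its vertices are the \emph{sinks}.
\end{itemize}
The vertices of $V_1,\dots,V_{p+1}$ are called \emph{internal}.

\paragraph{Arcs.}
For all $0\le j\le p$, $y\in\Omega_p$, and $i\in[t_j]$, add the arc
\[
   e_j(y,i):\qquad [y,i]_j\ \longrightarrow\ [\,y,\ F_j(y_{\le j},i)\,]_{j+1}.
\]
An arc that is added more than once is kept once. Also add arcs from $[y,1]_{p+1}$
and $[y,2]_{p+1}$ to the sink $y$, for every $y$.

\paragraph{The bipartite graph.}
The graph $G$ has a left vertex $u^+$ for each source or internal vertex $u$, and a
right vertex $u^-$ for each internal vertex or sink $u$. It has an edge $u^+v^-$ for
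each arc $u\to v$, and an \emph{idle edge} $u^+u^-$ for each internal vertex $u$. The
two sides have a common size $\nu$. By \ref{L1} and $p\ge2$,
\begin{equation}\label{eq:size}
   \nu=N+\sum_{j=1}^{p+1}|V_j|\le\bigl(1.01\,p(p+1)+3\bigr)N\le1.01\,(p+1)^2N,
   \qquad\text{so}\qquad \eps_p\,\nu\le0.34N .
\end{equation}
For vertex cover we use the subgraph $G'$ of $G$ obtained by deleting the edges
that correspond to the arcs $[y,2]_{p+1}\to y$.

\paragraph{Edge ownership.}
For $0\le j\le p$, the edges at the left vertices $u^+$ with $u\in V_j$ depend only on
$F_j$. We give them to the holder of $F_j$. The edges at $u^+$ with $u\in V_{p+1}$ do
not depend on the input, and we give them to the holder of $F_p$. In both $G$ and
$G'$, all edges at a left vertex thus have the same owner.

\subsection{Matching Structure}

The \emph{true path} of $y\in\Omega_p$ is the directed path
\[
   P(y):\qquad[y,I_0(y)]_0\to[y,I_1(y)]_1\to\dots\to[y,I_{p+1}(y)]_{p+1}\to y .
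\]
Its first $p+1$ arcs are $e_j(y,I_j(y))$ for $0\le j\le p$.

\begin{lemma}\label{lem:perfect}
The true paths are vertex-disjoint. Their arcs, together with the idle edges of
the internal vertices that they avoid, form a perfect matching of $G$.
\end{lemma}

\begin{proof}
It suffices to recover $y$ from any vertex of $P(y)$. This is immediate in layers
$0$, $p+1$, and $p+2$. For $j\in[p]$, the vertex $[y,I_j(y)]_j$ displays every
coordinate of $y$ except $y_j$. The prefix $y_{<j}$ determines $i=I_j(y)$, and
$\phi^j_i$ is injective, so $y_j$ is determined too. The second statement follows
because the true paths cover all sources and all sinks.
\end{proof}

Call a sink $y$ \emph{clean} if $y_j\notin K^j_{I_j(y)}$ for every $j\in[p]$. The set of
clean sinks depends only on $F_0,\dots,F_{p-1}$.

\begin{lemma}\label{lem:many-clean}
For every input, at least $0.364N$ sinks are clean.
\end{lemma}

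\begin{proof}
Choose $y_1,\dots,y_p$ in order. The pointer $I_j(y)$ is determined before $y_j$ is
chosen. So by \ref{L2}, the fraction of clean sinks is at least
\[
   \Bigl(1-\frac{1.01}{p+1}\Bigr)^p
   =\Bigl(1-\frac{0.01}p\Bigr)^p\Bigl(1+\frac1p\Bigr)^{-p}
   \ge\frac{0.99}e>0.364 .\qedhere
\]
\end{proof}

The next lemma is the key property of the construction.

\begin{lemma}\label{lem:unique}
If $y$ is clean, then $P(y)$ is the only directed path in $D$ from a source to $y$.
\end{lemma}

\begin{proof}
Take any such path. Write its first $p+1$ arcs as
$e_0(y^0,i_0),\dots,e_p(y^p,i_p)$, choosing any name for an arc that has several.
The path ends at $y$, so $y^p=y$. For $j\in[p]$, consecutive arcs meet in $V_j$, which
means that
\begin{equation}\label{eq:meet}
   [y^{j-1},h_j]_j=[y^j,i_j]_j,
   \qquad\text{where }h_j:=F_{j-1}\bigl(y^{j-1}_{\le j-1},i_{j-1}\bigr).
\end{equation}
In particular, $y^{j-1}$ and $y^j$ agree outside coordinate $j$. Going from $y^j$ to
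$y^p$ therefore changes only coordinates larger than $j$, so
\begin{equation}\label{eq:prefix}
   y^j_{\le j}=y_{\le j}\qquad\text{for }0\le j\le p.
\end{equation}

We show by induction that $i_j=I_j(y)$. This holds for $j=0$ because $t_0=1$.
Suppose that $i_{j-1}=I_{j-1}(y)$. Then \eqref{eq:prefix} gives $h_j=I_j(y)$. By
\eqref{eq:prefix} again, coordinate $j$ of \eqref{eq:meet} reads
\[
   \phi^j_{h_j}(y^{j-1}_j)=\phi^j_{i_j}(y_j).
\]
If $i_j\ne h_j$, then \ref{L3} gives $y_j\in K^j_{h_j}=K^j_{I_j(y)}$, which is impossible
because $y$ is clean. So $i_j=h_j=I_j(y)$, completing the induction.

Since $\phi^j_{h_j}$ is injective, the same equation gives $y^{j-1}_j=y_j=y^j_j$, and
hence $y^{j-1}=y^j$. Thus every $y^j$ equals $y$, and the path is $P(y)$.
\end{proof}

\subsection{Decoding from a Large Matching or a Small Cover}

A set $M$ of left--right pairs \emph{reaches} a sink $y$ if there is a sequence
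$u_0,\dots,u_{p+2}=y$ with $u_j\in V_j$ and $u_j^+u_{j+1}^-\in M$ for all $j\le p+1$. This
can be checked from $M$ alone. If $M\subseteq E(G)$, such a sequence is a directed
path of $D$.

\begin{lemma}\label{lem:reach}
A matching $M$ of $G$ with $\nu-r$ edges reaches all but at most $r$ sinks.
\end{lemma}

\begin{proof}
The idle edges form a matching $M_0$ of size $\nu-N$. It leaves exposed only the
sources on the left and the sinks on the right. The symmetric difference of $M$ and
$M_0$ contains at least $|M|-|M_0|=N-r$ vertex-disjoint $M_0$-augmenting paths. The
$M$-edges of each one are the arcs of a directed path from a source to a sink.
\end{proof}

\begin{lemma}\label{lem:decode}
There are two decoders, each using only $F_0,\dots,F_{p-1}$ and a proposed solution,
with the following guarantees.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every input, the first decoder wins \SR{} when it is given any
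$(1-\eps_p)$-approximate maximum matching of $G$.
\item For all but an $e^{-\Omega(N)}$ fraction of inputs, the second decoder wins
\SR{} when it is given any $(1+\eps_p/2)$-approximate minimum vertex cover of $G'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Given $M$, let $Y$ be the set of clean sinks that $M$ reaches. For $y\in Y$, take a
sequence that reaches $y$, and report the value $i$ for which $u_{p+1}=[y,i]_{p+1}$.

Suppose that $M$ is a $(1-\eps_p)$-approximate maximum matching of $G$. By
Lemma~\ref{lem:perfect} and \eqref{eq:size}, $|M|\ge\nu-0.34N$.
Lemmas~\ref{lem:many-clean} and~\ref{lem:reach} give
$|Y|\ge0.364N-0.34N\ge N/100$. By Lemma~\ref{lem:unique}, the sequence that reaches
$y\in Y$ is $P(y)$. So the reported value is $I_{p+1}(y)$.

(ii) Let $M^\circ$ be the perfect matching that Lemma~\ref{lem:perfect} gives when
$F_p$ is replaced by the constant table $1$. It depends only on $F_0,\dots,F_{p-1}$.
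Every pair of $M^\circ$ is an edge of the actual graph $G'$, except possibly the pairs
\[
   m_y:=\bigl([y,I_p(y)]_p^+,\ [y,1]_{p+1}^-\bigr),\qquad y\in\Omega_p .
\]
Moreover, $m_y$ is an edge of $G'$ if $I_{p+1}(y)=1$. Given a vertex set $Q$, the decoder
lets $Y$ be the set of $y$ for which $m_y$ has no endpoint in $Q$, and reports the value
$2$ for all of them. If $Q$ is a vertex cover of $G'$, then every report is correct.
In that case $Q$ also meets every pair of $M^\circ$ other than the $m_y$ with $y\in Y$, so
$|Y|\ge\nu-|Q|$.

It remains to bound $|Q|$. Given $F_0,\dots,F_{p-1}$, the values $I_{p+1}(y)$ are
independent and uniform in $[2]$. By Lemma~\ref{lem:many-clean} and Hoeffding's
inequality, with probability $1-e^{-\Omega(N)}$ at least $0.18N$ clean sinks have
$I_{p+1}(y)=2$. The last arc of their true paths is missing from $G'$, so by
Lemma~\ref{lem:unique} no matching of $G'$ reaches them. Lemma~\ref{lem:reach} gives
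$\mu(G')\le\nu-0.18N$. By K\H onig's theorem and \eqref{eq:size}, a
$(1+\eps_p/2)$-approximate cover has $|Q|\le\nu-0.18N+0.17N$. Hence $|Y|\ge N/100$.
\end{proof}

\subsection{Simulating the Streaming Algorithm}

\begin{lemma}\label{lem:simulate}
Suppose that one of the two problems in Lemma~\ref{lem:decode} is solved with
probability at least $\rho$, either by a $p$-pass vertex-arrival algorithm with space
$s$, or by a two-party protocol with $p$ messages and cost $s$. Then a staggered
protocol of cost at most $p^2s$ wins \SR{} with probability at least
$\rho-e^{-\Omega(N)}$.
\end{lemma}

\begin{proof}
In the streaming case, give $F_j$ to player $j$, for $0\le j\le p$. The stream lists
the left vertices owned by players $p,p-1,\dots,0$, in this order. In its turn, a
player runs the algorithm on its part of the stream and passes on the memory
state. Number the turns $1,\dots,p(p+1)$. Turn $r$ belongs to player
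$(-r)\bmod(p+1)$.

For $0\le j\le p$, let stage $j$ consist of turns $jp+1,\dots,jp+p$. The one player with
no turn in this stage is $(-jp)\bmod(p+1)=j$. The memory states of stages
$0,\dots,p-1$ are written on the blackboard, at a cost of $p^2s$ bits. Player $p$ has no
turn in stage $p$. So the algorithm's output is determined by the blackboard,
$F_0,\dots,F_{p-1}$, and the coins.

In the two-party case, give the tables with odd index to Alice and the others to
Bob. Let stage $j$ be message $j+1$, whose sender does not hold $F_j$. The receiver of
the last message holds $F_{p-1}$, and therefore does not hold $F_p$. So the output is
again determined by the transcript, $F_0,\dots,F_{p-1}$, and the coins.

In both cases, apply the decoder of Lemma~\ref{lem:decode} to the output. The
decoder does not use $F_p$, so the resulting protocol is staggered.
\end{proof}

\subsection{Parameter Choice and Proof}\label{sec:params}

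\begin{proof}[Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:two}(i)]
We have $q=p+1\le\log n$. By Proposition~\ref{prop:system}, there is an absolute
constant $C_1\ge1$ such that, with $\Lambda:=C_1p^2\log\log n$, every integer
$2\le t\le n$ admits a $(q,t)$-system with
\begin{equation}\label{eq:Lambda}
   t^2|B|\le t^\Lambda .
\end{equation}
Set $C:=3C_1$, so that $\eta=(3\Lambda)^{-p}$. For large $n$, the bound on $p$ gives
$3\Lambda\le(\log\log n)^3$, and then $(3\Lambda)^p\le\sqrt{\log n}$. Hence
$n^\eta\ge2^{\sqrt{\log n}}$.

Let $t_p:=\lceil n^{3\eta}\rceil\le n^{4\eta}$. Since $p\ge2$, we have
$t_p^{\Lambda^p}\le n^{4/3^p}\le n^{4/9}$. For $j=p,p-1,\dots,1$, choose a
$(q,t_j)$-system that satisfies \eqref{eq:Lambda}, and if $j\ge2$ set
\[
   t_{j-1}:=t_j^2\,|B_j| .
\]
By induction $t_j\le t_p^{\Lambda^{p-j}}\le n$, so these systems exist. Condition
\eqref{eq:growth} holds because $t_j\ge t_{j+1}$. Furthermore,
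\[
   |B_1|\cdots|B_p|\le t_1|B_1|\le t_p^{\Lambda^p}\le n^{4/9}.
\]
Now replace the first system by a disjoint union of copies of itself, so that
\[
   \frac n{6(p+1)^2}\le N\le\frac n{3(p+1)^2}.
\]
This does not affect \eqref{eq:growth}, in which $B_1$ does not appear. By
\eqref{eq:size}, the graphs $G$ and $G'$ have $2\nu\le n$ vertices. Add isolated vertices
to make the count exactly $n$.

Consider an algorithm with space $s$, or a two-party protocol with cost $s$, that
succeeds with probability at least $n^{-\eta}$. Lemma~\ref{lem:simulate} gives a
staggered protocol of cost at most $p^2s$ that wins with probability at least
$n^{-\eta}/2$. By Theorem~\ref{thm:game},
\[
   p^2s\ \ge\ \frac{n^{3\eta}}{2p}\Bigl(\frac{n^{1-\eta}}{1200(p+1)^2}-1\Bigr).
\]
Thus $s=\Omega(n^{1+2\eta}/p^5)$. Since $n^\eta\ge2^{\sqrt{\log n}}$ and $p\le\log\log n$,
we conclude that $s\ge n^{1+\eta}$ for large $n$.
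\end{proof}

\section{A Protocol for Few Players}\label{sec:upper}

We apply the extragradient method \cite{Kor76,Nem04} to a Lagrangian of the matching
linear program. A method of this type was used for streaming matching in
\cite{AJJST22}, with a logarithmic dependence on $n$ in the number of passes. Here each
player can project exactly onto its own polytope of vertex loads. This lets us
work in the Euclidean norm and avoid that dependence.

\begin{proof}[Proof of Theorem~\ref{thm:two}(ii)]
Let $G=(V,E)$ be the input graph, and assume that $\mu:=\mu(G)\ge1$. The \emph{load
vector} of a fractional matching lists the total weight at each vertex. Let
$Q_a\subseteq[0,1]^V$ be the polytope of load vectors of fractional matchings that use
only edges of player $a$. Let $\mathcal Z:=Q_1\times\dots\times Q_k\times[0,2]^V$. For
$z=(x,y)=(x_1,\dots,x_k,y)\in\mathcal Z$, put $Sx:=\sum_ax_a$ and
\[
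   L(x,y):=\tfrac12\ip{\one}{Sx}+\ip{y}{\one-Sx},\qquad
   g(z):=\bigl(y-\tfrac12\one,\ \dots,\ y-\tfrac12\one,\ \one-Sx\bigr).
\]
The map $g$ is $\sqrt k$-Lipschitz. For $z'=(x',y')$, we have
$\ip{g(z)}{z-z'}=L(x',y)-L(x,y')$.

\emph{The protocol.}
Let $\lambda:=1/\sqrt k$, $R:=\lceil10\sqrt k/\eps\rceil$, and $z_0:=0$. For $0\le r<R$,
compute the Euclidean projections
\[
   w_r:=\mathrm{proj}_{\mathcal Z}\bigl(z_r-\lambda\tilde g(z_r)\bigr),\qquad
   z_{r+1}:=\mathrm{proj}_{\mathcal Z}\bigl(z_r-\lambda\tilde g(w_r)\bigr).
\]
Here $\tilde g$ is $g$, except that the entries of each $x_a$ are rounded to multiples of
$n^{-6}$ before $Sx$ is formed. The projection acts on each block separately. Player
$a$ keeps block $a$ exactly and writes its rounded value on the blackboard. Everyone
computes the last block from the blackboard. So an iteration takes two rounds, with
$O(n\log n)$ bits per player.

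Let $(\bar x,\bar y)$ be the average of the $w_r$. In a final round, player $a$ writes a
forest of its own edges that supports a fractional matching with load vector
$\bar x_a$. Such a forest exists: every cycle is even, so we can shift weight
alternately around it until an edge vanishes, without changing any load. The output
is a maximum matching of the union $H$ of the forests.

\emph{Convergence.}
Fix $z'\in\mathcal Z$, and write $z,w,z^+$ for $z_r,w_r,z_{r+1}$. The vector $\tilde g-g$
is supported on the last block, where its $n$ entries are at most $kn^{-6}\le n^{-5}$
in absolute value. The optimality conditions of the two projections and the
Lipschitz bound give
\begin{align*}
   \lambda\ip{g(w)}{z^+-z'}
      &\le\tfrac12\bigl(\|z-z'\|^2-\|z^+-z'\|^2-\|z-z^+\|^2\bigr)+2\lambda n^{-4},\\
   \lambda\ip{g(z)}{w-z^+}
      &\le\tfrac12\bigl(\|z-z^+\|^2-\|w-z^+\|^2-\|z-w\|^2\bigr)+2\lambda n^{-4},\\
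   \lambda\ip{g(w)-g(z)}{w-z^+}
      &\le\tfrac12\bigl(\|z-w\|^2+\|w-z^+\|^2\bigr).
\end{align*}
The left sides add up to $\lambda\ip{g(w)}{w-z'}$. Adding the three inequalities and
averaging over $r$, we obtain
\begin{equation}\label{eq:gap}
   L(x',\bar y)-L(\bar x,y')\le\frac{\|z'\|^2}{2\lambda R}+4n^{-4}
   \le\frac{\eps}{20}\|z'\|^2+\frac{\eps\mu}2 .
\end{equation}

\emph{The size of the output.}
Let $\sigma:=\frac12\ip{\one}{S\bar x}$ be the total weight on the forests. Let
$V^*:=\{v:(S\bar x)_v>1\}$ be the set of overloaded vertices, and let
$\omega:=\sum_{v\in V^*}((S\bar x)_v-1)$. Removing weight at most $\omega$ leaves a
fractional matching of the bipartite graph $H$. Hence
$\sigma-\omega\le\mu(H)\le\mu$.

Let $x'$ consist of the load vectors of the players' shares of a maximum matching.
Then $\|x'\|^2=2\mu$ and $L(x',\bar y)\ge\mu$. Let $y'$ equal $2$ on $V^*$ and $0$
elsewhere. Then $L(\bar x,y')=\sigma-2\omega$ and
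$\|y'\|^2=4|V^*|\le8\sigma\le8\mu+8\omega$. By \eqref{eq:gap},
\[
   \mu-\sigma+2\omega\le\frac\eps{20}(10\mu+8\omega)+\frac{\eps\mu}2\le\eps\mu+\omega .
\]
Therefore $\mu(H)\ge\sigma-\omega\ge(1-\eps)\mu$.
\end{proof}

\begin{thebibliography}{FLNRRS02}\small

\bibitem[AG18]{AG18}
K.~J. Ahn and S.~Guha.
Access to data and number of iterations: dual primal algorithms for maximum matching
under resource constraints. \emph{ACM Trans.\ Parallel Comput.}, 2018.

\bibitem[A25]{A25}
S.~Assadi.
A simple $(1-\eps)$-approximation semi-streaming algorithm for maximum (weighted)
matching. \emph{TheoretiCS} 4, 2025.

\bibitem[AJJST22]{AJJST22}
S.~Assadi, A.~Jambulapati, Y.~Jin, A.~Sidford, and K.~Tian.
Semi-streaming bipartite matching in fewer passes and optimal space. \emph{SODA}, 2022.

\bibitem[AJX26a]{AJX26a}
S.~Assadi, M.~Jiang, and M.~Xiang.
Semi-streaming matching in a single pass I: a new framework for lower bounds via
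blueprints. \emph{STOC}, 2026. arXiv:2607.14644.

\bibitem[AJX26b]{AJX26b}
S.~Assadi, M.~Jiang, and M.~Xiang.
Semi-streaming matching in a single pass II: greedy is optimal.
arXiv:2607.14656, 2026.

\bibitem[AKNS24]{AKNS24}
S.~Assadi, C.~Konrad, K.~K. Naidu, and J.~Sundaresan.
$O(\log\log n)$ passes is optimal for semi-streaming maximal independent set.
\emph{STOC}, 2024.

\bibitem[ALT21]{ALT21}
S.~Assadi, S.~C. Liu, and R.~E. Tarjan.
An auction algorithm for bipartite matching in streaming and massively parallel
computation models. \emph{SOSA}, 2021.

\bibitem[AS23]{AS23}
S.~Assadi and J.~Sundaresan.
Hidden permutations to the rescue: multi-pass semi-streaming lower bounds for
approximate matchings. \emph{FOCS}, 2023. arXiv:2310.05728.

\bibitem[CKP$^+$21]{CKP21}
L.~Chen, G.~Kol, D.~Paramonov, R.~R. Saxena, Z.~Song, and H.~Yu.
Almost optimal super-constant-pass streaming lower bounds for reachability.
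\emph{STOC}, 2021.

\bibitem[FKMSZ05]{FKMSZ05}
J.~Feigenbaum, S.~Kannan, A.~McGregor, S.~Suri, and J.~Zhang.
On graph problems in a semi-streaming model. \emph{Theoret.\ Comput.\ Sci.} 348, 2005.

\bibitem[FLNRRS02]{FLNRRS02}
E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld, and A.~Samorodnitsky.
Monotonicity testing over general poset domains. \emph{STOC}, 2002.

\bibitem[GKK12]{GKK12}
A.~Goel, M.~Kapralov, and S.~Khanna.
On the communication and streaming complexity of maximum bipartite matching.
\emph{SODA}, 2012.

\bibitem[GO13]{GO13}
V.~Guruswami and K.~Onak.
Superlinear lower bounds for multipass graph processing. \emph{CCC}, 2013.

\bibitem[Kap13]{Kap13}
M.~Kapralov.
Better bounds for matchings in the streaming model. \emph{SODA}, 2013. arXiv:1206.2269.

\bibitem[KN24]{KN24}
C.~Konrad and K.~K. Naidu.
An unconditional lower bound for two-pass streaming algorithms for maximum matching
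approximation. \emph{SODA}, 2024.

\bibitem[KNWW26]{KNWW26}
C.~Konrad, K.~K. Naidu, A.~Walton, and Y.~Wang.
On the Assadi Liu Tarjan auction algorithm for bipartite matching: simplification,
alternative analysis, and hard instance. arXiv:2607.07439, 2026.

\bibitem[Kor76]{Kor76}
G.~M. Korpelevich.
The extragradient method for finding saddle points and other problems.
\emph{Ekonomika i Matematicheskie Metody} 12, 1976.

\bibitem[LNNS26]{LNNS26}
Y.~P. Liu, K.~Naidu, H.-A. Nguyen, and J.~Sundaresan.
An unconditional space-approximation lower bound for semi-streaming matching.
arXiv:2610.36577, 2026.

\bibitem[Nem04]{Nem04}
A.~Nemirovski.
Prox-method with rate of convergence $O(1/t)$ for variational inequalities with
Lipschitz continuous monotone operators and smooth convex-concave saddle point
problems. \emph{SIAM J.\ Optim.} 15, 2004.

\bibitem[Ter26]{Ter26}
T.~Terao.
Improved pass complexity for semi-streaming matching in general graphs via budgeted
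price approach. arXiv:2610.22718, 2026.

\end{thebibliography}

\appendix

\section{Additional Preliminaries}\label{app:gadget}

We construct $(q,t)$-systems by shifting the points of a grid along nearly
orthogonal directions, which is the method of \cite{FLNRRS02}.

\begin{proof}[Proof of Proposition~\ref{prop:system}]
Let $d:=160000\,q^2\lceil\log t\rceil$ and $m:=400\,qd$. There are vectors
$v_1,\dots,v_t\in\{-1,1\}^d$ with
\begin{equation}\label{eq:orth}
   |\ip{v_i}{v_{i'}}|\le\frac d{200q}\qquad\text{for all }i\ne i'.
\end{equation}
Indeed, by Hoeffding's inequality a pair of independent uniform vectors violates
\eqref{eq:orth} with probability at most $2\exp(-d/(80000q^2))\le2/t^2$, and there are
fewer than $t^2/2$ pairs. Define
\[
   B:=[m]^d,\qquad U:=\{1-q,\dots,m+q\}^d\times\{0,\dots,q-1\}.
\]
Then $\log|B|=d\log m=O(q^2\log t\cdot\log(q\log t))$. Property \ref{L1} holds because
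$|U|/|B|=q(1+2q/m)^d\le qe^{1/200}<1.01q$.

For $x\in\mathbb Z^d$, let $r_i(x)\in\{0,\dots,qd-1\}$ be the residue of $\ip{x}{v_i}$
modulo $qd$. For $y\in B$, define
\[
   \phi_i(y):=(y-c\,v_i,\ c),\qquad\text{where }c:=\lfloor r_i(y)/d\rfloor .
\]
This pair lies in $U$. The map $\phi_i$ is injective, since $\phi_i(y)=(x,c)$ implies
$y=x+cv_i$. As $\ip{v_i}{v_i}=d$, every $(x,c)\in\phi_i(B)$ satisfies $0\le r_i(x)<d$.

Let $K_i$ be the set of $y\in B$ for which $\ip{y}{v_i}$ is congruent modulo $qd$ to an
integer in $[-d/200,\ d+d/200)$. This interval contains exactly $1.01d\le qd$ integers.
Since $qd$ divides $m$ and the first entry of $v_i$ is $\pm1$, the residue $r_i(y)$ is
uniform when $y$ is uniform in $B$. Hence $|K_i|=1.01|B|/q$, which gives \ref{L2}.

Finally, suppose that $i'\ne i$ and $\phi_{i'}(y)=(x,c)\in\phi_i(B)$. Then
\[
   \ip{y}{v_i}=\ip{x}{v_i}+c\,\ip{v_{i'}}{v_i}.
\]
The first term is congruent to an integer in $[0,d)$. By \eqref{eq:orth} and $c<q$, the
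second has absolute value less than $d/200$. So $y\in K_i$, which gives \ref{L3}.
\end{proof}

\end{document}
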